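\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=\rm{(\arabic*)}}
\usepackage[colorlinks,linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dashto}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Br}{Br}
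\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\subjclass[2020]{14E07, 14E05, 14E30, 14J45, 16H10}
\keywords{Cremona group; generators; involutions; abelianisation; conic bundles; Sarkisov links}

\title[Generators of the Cremona group of space]{Generators and abelian quotients of the Cremona group of space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an integer $g$ such that every birational transformation of $\PP^3_\CC$ is a product of involutions, each preserving the members of a pencil of rational surfaces, and of one map of genus at most $g$. The same holds on every rationally connected threefold. We also compute the abelianisation of $\Bir(\PP^3_\CC)$ modulo maps of bounded gonality: it is exactly the quotient constructed by Blanc, Lamy and Zimmermann.
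\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorem of Noether and Castelnuovo, linear maps and one quadratic involution generate $\Bir(\PP^2_\CC)$. Over a perfect field, Schneider showed that it suffices to take the maps preserving a pencil of lines or conics, together with the maps whose base points have bounded degree \cite[\S6.1]{Sch}. She also used the base points of large degree to construct abelian quotients \cite[Theorem 3]{Sch}. Lamy and Schneider then proved that these groups are generated by involutions \cite{LS}.

The search for generators in dimension three goes back to Enriques (see the introduction of \cite{BLZ}), and the main known results say that certain sets are too small. Maps of bounded degree do not generate $\Bir(\PP^3_\CC)$ \cite{Pan}, and neither do linear and Jonqui\`eres maps \cite[Theorem C]{BLZ}. Further obstructions come from fibrations in cubic surfaces \cite{BY} and from rigid involutions \cite{Zik}. The purpose of this article is to prove a positive result.

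We work over $\CC$. Let $X$ be a smooth projective threefold and let $f\in\Bir(X)$. Every surface contracted by $f$ or $f^{-1}$ is birational to $\PP^1\times\Gamma$ for a smooth curve $\Gamma$. The \emph{genus} and the \emph{gonality} of $f$ are the largest genus and the largest gonality of these curves \cite{Fru,Lam,BCDP}. The maps of genus at most $g$ form a subgroup $G_g(X)$, and those of gonality at most $\gamma$ form a subgroup $G^\gamma(X)$. For $X=\PP^3$ all these subgroups are proper. We write $\Inv(X)$ for the normal subgroup generated by the involutions that preserve every member of some pencil of rational surfaces.

\begin{theorem}\label{thm:gen}
For every smooth projective rationally connected threefold $X$ there is an integer $g$ such that
\[
\Bir(X)=\Inv(X)\cdot G_g(X).
\]
In particular, every Cremona transformation of $\PP^3$ is a product of involutions and of one map whose genus is bounded by an absolute constant.
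\end{theorem}

Thus Frumkin's filtration by the genus, which is infinite, stabilises modulo involutions. If $H$ is a group with no element of order two, every homomorphism $\Bir(\PP^3)\to H$ is determined by its restriction to $G_g(\PP^3)$. Dolgachev's question whether $\Bir(\PP^3)$ is generated by involutions (see \cite{BSY}) is reduced to maps of bounded genus. We do not decide that question here, and our constants are not effective.

Theorem~\ref{thm:gen} is special to dimension three. For $n\geq4$, Lin and Shinder proved that the values of their motivic invariant on $\Bir(\PP^n)$ do not form a bounded family \cite{LSh}, although this invariant vanishes on involutions.

The closest earlier work is that of Blanc, Cheltsov, Duncan and Prokhorov \cite{BCDP}. They bound the genus of \emph{all} elements of $\Bir(X)$ when $X$ is birational neither to a conic bundle nor to a fibration in cubic surfaces, and they show that no bound exists otherwise. From them we take the idea of comparing the fibres of a del Pezzo fibration only at the two ends of a sequence of links. The main new difficulty comes from conic bundles, where the base can change by an arbitrary plane Cremona transformation. It is overcome by the following bounded form of the Sarkisov program. (Degrees are defined in Section~\ref{sec:bounded}.)

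\begin{theorem}\label{thm:chain}
For every smooth projective rationally connected threefold $X$ there is an integer $d$ such that each $f\in\Bir(X)$ factors as
\[
X=V_0\dashto V_1\dashto\cdots\dashto V_N=X,
\]
where the $V_i\subset\PP^d$ are threefolds of degree at most $d$, and each step either has degree at most $d$, or sends a pencil of rational surfaces of degree at most $d$ to another such pencil.
\end{theorem}

We then turn to abelian quotients. A Sarkisov link of type II between conic bundles is an elementary transformation above a curve $\Gamma$ of the base. Its \emph{marking} is the conic bundle together with $\Gamma$, taken up to birational maps that respect the fibration and the curve. Let $M_\gamma$ be the set of markings of such links between rational threefolds for which $\gon(\Gamma)>\gamma$. This set has the cardinality of $\CC$, as one sees from the elementary transformations of $\PP^1\times\PP^2$ above smooth plane curves. For large $\gamma$, Blanc, Lamy and Zimmermann proved that counting links modulo two defines a homomorphism
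\[
\Phi\colon\Bir(\PP^3)\to\bigoplus_{M_\gamma}\ZZ/2\ZZ
\]
\cite[Theorem D]{BLZ}. It is the counterpart of Schneider's homomorphism, with the gonality in place of the degree of a base point. We show that $\Phi$ is universal.

\begin{theorem}\label{thm:ab}
For every sufficiently large $\gamma$, the homomorphism $\Phi$ is surjective and its kernel is $[\Bir(\PP^3),\Bir(\PP^3)]\cdot G^\gamma(\PP^3)$. In other words, the quotient of $\Bir(\PP^3)^{\mathrm{ab}}$ by the image of $G^\gamma(\PP^3)$ is
\[
\bigoplus_{M_\gamma}\ZZ/2\ZZ .
\]
\end{theorem}

The homomorphism of \cite{BLZ} lifts to a free product of such direct sums. We do not know whether the kernel of this lift is the normal closure of $G^\gamma(\PP^3)$.

Section~\ref{sec:prelim} recalls the Sarkisov program and collects some boundedness statements. Section~\ref{sec:orders} contains an approximation lemma for quaternion algebras, which is used for both Theorem~\ref{thm:gen} and Theorem~\ref{thm:ab}. Theorems~\ref{thm:chain}, \ref{thm:gen} and~\ref{thm:ab} are proved in Sections~\ref{sec:chain}, \ref{sec:gen} and~\ref{sec:ab} respectively.

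\section{Preliminaries}\label{sec:prelim}

\subsection{Models and fibrations}

Fix a smooth projective rationally connected threefold $X$ and put $L=\CC(X)$. A \emph{model} is a projective variety $V$ together with an identification $\CC(V)=L$. Any two models are related by the birational map that induces the identity of $L$. We identify $\Bir(X)$ with $\Aut(L/\CC)$. It acts on models by changing the identification, so factorising $f$ amounts to joining the models $X$ and $fX$. By a \emph{divisor of $V$} we mean a prime divisor of its normalisation, viewed as a valuation of $L$. We write $q(E)$ for the irregularity of a smooth projective model of a divisor $E$.

\begin{definition}
A \emph{pencil} is a subfield $k=\CC(t)$ of $L$ such that $L$ is the function field of a geometrically rational surface over $k$. A divisor is \emph{vertical} for $k$ if its valuation is non-trivial on $k$.

A \emph{conic field} is a subfield $F\supset\CC$ such that $L$ is the function field of a smooth conic over $F$. We denote the class of this conic by $\alpha\in\Br(F)[2]$. A \emph{ruling} of $F$ is a subfield $k=\CC(t)$ such that $F=k(u)$ for some $u$. We write $r(F,k)$ for the number of geometric points of $\PP^1_k$ at which $\alpha$ ramifies.
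\end{definition}

A conic field is the function field of a rationally connected, hence rational, surface. Every ruling is a pencil, and by Tsen's theorem every pencil contained in $F$ is a ruling of $F$. If $F=\CC(t,u)$ and $\alpha$ is the symbol $(a,b)$ with $a,b\in\CC[t,u]$, we obtain a model
\[
W_{a,b}=\overline{\{a(t,u)x^2+b(t,u)y^2=1\}}\subset\PP^4 .
\]
The group $\Aut(L/F)$ is the special orthogonal group of a ternary form. By the Cartan--Dieudonn\'e theorem it is generated by involutions, so it lies in $\Inv(X)$.

\subsection{Sarkisov links}

Three-dimensional Mori fibre spaces are $\mathbb Q$-factorial and terminal. We use the four types of links as in \cite[\S3]{BCDP}. The \emph{base of a link} is the variety at the bottom of its diagram, and it is dominated by the bases of the two Mori fibre spaces.

\begin{fact}[{\cite[Theorem 3.7]{Cor}}]\label{fact:corti}
Any two models $Y,Y'$ that are Mori fibre spaces are joined by a sequence of links $Y=Y_0\dashto\cdots\dashto Y_N=Y'$. It can be chosen so that, whenever the link from $Y_i$ starts by extracting a divisor, the centre of this divisor lies in the base locus of $Y_i\dashto Y'$.
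\end{fact}

A link over a point has a \emph{central model} $\bar Y$. This is a terminal Fano threefold, not necessarily $\mathbb Q$-factorial, which is isomorphic in codimension one to the top row of the link \cite[Remark 3.10]{BLZ}. An end of the link whose base has positive dimension is isomorphic to $\bar Y$ in codimension one. An end whose base is a point is the target of a birational contraction from $\bar Y$. By \cite{KMMT} there is an integer $m$ such that $-mK$ is very ample of bounded degree on every terminal Fano threefold. We always use this embedding.

We also need the classification of links between surfaces. Let $k$ be the field of rational functions in one variable over an algebraically closed field of characteristic zero. A \emph{Mori surface} over $k$ is a del Pezzo surface of Picard rank one or a relatively minimal conic bundle over $\PP^1_k$. It has a $k$-point \cite[IV.6]{Kol}. A conic bundle $S$ of this kind has $8-K_S^2$ geometric singular fibres, and they lie over the ramification points of its generic fibre.

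\begin{fact}[{\cite[Theorems 2.5, 2.6 and \S4]{Isk}}]\label{fact:isk}
Birational maps between Mori surfaces are compositions of links and isomorphisms. A Mori surface $S$ is $k$-rational if and only if $K_S^2\geq5$. If $K_S^2\leq4$, the links from $S$ are, up to isomorphism, the following.
\begin{enumerate}[label=\rm(\alph*)]
\item Geiser and Bertini involutions of a del Pezzo surface of Picard rank one.
\item The blow-up of a $k$-point of a quartic del Pezzo surface, which gives a conic bundle with $K^2=3$, and its inverse.
\item Elementary transformations of a conic bundle.
\item The exchange of two conic bundle structures on one surface with $K^2\in\{1,2,4\}$. For $K^2\leq2$, the two structures are exchanged by a biregular involution.
\end{enumerate}
\end{fact}

\subsection{Bounded models}\label{sec:bounded}

A \emph{$d$-model} is a model $V\subset\PP^d$ of degree at most $d$. A rational map from $V$ to $\PP^d$ has \emph{degree at most $d$} if its graph has degree at most $d$ in the Segre embedding. A pencil has \emph{degree at most $d$ on $V$} if this holds for one of its generators $t\colon V\dashto\PP^1$. By the theory of Chow varieties, all these objects are parametrised by schemes of finite type. In particular, compositions and inverses of birational maps of bounded degree have bounded degree. We put
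\[
\cD_g(V)=\{\text{divisors $E$ of $V$ with } q(E)>g\}.
\]

\begin{lemma}\label{lem:spread}
For every $d$ there is an integer $e$ such that the following hold for every $d$-model $V$.
\begin{enumerate}
\item\label{it:q} If $V'$ is a $d$-model and $V\dashto V'$ has degree at most $d$, then $\cD_e(V)=\cD_e(V')$. If $k$ is a pencil of degree at most $d$ on $V$, then $q(E)\leq e$ for every divisor $E$ of $V$ that is vertical for $k$.
\item\label{it:mmp} Let $k$ be a pencil of degree at most $d$ on $V$. There is a map of degree at most $e$ from $V$ to an $e$-model on which $k$ defines a morphism to $\PP^1$, whose generic fibre $S$ is either $\PP^2_k$ or a Mori surface with $K_S^2\leq4$. If $S$ is a conic bundle with base field $F$, there is also a map of degree at most $e$ from $V$ to a model $W_{a,b}$ with $k=\CC(t)$, $F=\CC(t,u)$ and $\deg a,\deg b\leq e$.
\item\label{it:conic} Let $F$ be a conic field. Suppose that the general fibre of the corresponding rational fibration is a smooth rational curve of degree at most $d$, contained in the smooth locus of $V$, with trivial normal bundle. Then there is a map of degree at most $e$ from $V$ to a model $W_{a,b}$ with $F=\CC(t,u)$ and $\deg a,\deg b\leq e$.
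\end{enumerate}
\end{lemma}

\begin{proof}
In each case the data lie in a family of finite type. For~\ref{it:conic}, note that a general fibre is a smooth point of a two-dimensional component of the Hilbert scheme of $V$. The fibration is therefore the rational map from $V$ to this component, and the components that parametrise curves of bounded degree form a bounded family.

By Noetherian induction it is enough to consider an irreducible family in which the relevant members are dense, and we may shrink its base and make a generically finite base change. So it suffices to carry out the construction on the geometric generic member, over an algebraically closed field $\Omega$, and to spread it out.

For~\ref{it:q}, we resolve the graph and each of the finitely many exceptional divisors in the family. The irregularities are then constant. For vertical divisors we do the same with the components of the members of the pencil, after adding the point of $\PP^1$ to the parameters.

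For~\ref{it:mmp}, the generic fibre of the pencil is geometrically rational over $\Omega(t)$, because rationality of surfaces is invariant under smooth deformations. We run the minimal model program over $\Omega(t)$ and replace the result by $\PP^2$ if $K^2\geq5$. In the conic bundle case we also diagonalise the generic conic. The Galois action on the geometric Picard group is given by a connected Galois cover of $\PP^1_\Omega$. Over a dense open set of parameters this cover stays connected, so the Mori surface specialises to a Mori surface of the same kind.

For~\ref{it:conic}, the base of the fibration is rational over $\Omega$ by the same deformation invariance. We choose coordinates $t,u$ on it and diagonalise the generic conic.
\end{proof}

\begin{lemma}\label{lem:brauer}
For every $d$ there is an integer $e$ such that the following hold.
\begin{enumerate}
\item\label{it:symbol} A class in $\Br(\CC(t,u))[2]$ whose ramification curve in $\PP^2$ has degree at most $d$ is a symbol $(a,b)$ with $\deg a,\deg b\leq e$.
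\item\label{it:iso} If $a,b,a',b'$ have degree at most $d$ and $(a,b)=(a',b')$, then there is a birational map $W_{a,b}\dashto W_{a',b'}$ over $\CC(t,u)$ of degree at most $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\subset\mathbb A^2$ be the complement of the ramification curve in~\ref{it:symbol}, and of the curve $aba'b'=0$ in~\ref{it:iso}. Since $U$ has trivial Picard group, $H^2(U,\ZZ/2\ZZ)$ is the group of $2$-torsion Brauer classes of $\CC(t,u)$ that are unramified on $U$. We use Noetherian induction again. After shrinking the base of the family and making an \'etale base change, these finite groups form a constant local system. They are thus identified with the corresponding group of the geometric generic member.

Over $\Omega(t,u)$ every $2$-torsion class is a symbol, because period and index coincide \cite{dJ}. Spreading out finitely many symbols gives~\ref{it:symbol}. In~\ref{it:iso}, the two symbols agree on some member, hence on the geometric generic member. There the two conics are isomorphic, and we spread out an isomorphism.
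\end{proof}

\section{Detour to quaternion algebras}\label{sec:orders}

Fix a conic field $F$ with a ruling $k$, put $r=r(F,k)$, and let $D$ be the quaternion algebra over $F$ of class $\alpha$. Then $\Aut(L/F)=D^*/F^*$. A closed point $p$ of $\PP^1_k$ has a local ring $O_p$ with valuation $v_p$. Its residue field is the function field of a complex curve $\Gamma_p$, and $\gon(\Gamma_p)\leq\deg p$.

We recall the dictionary between conic bundles and maximal orders \cite{AM,Rei}. If $D$ ramifies at $p$, it contains a unique maximal $O_p$-order. Otherwise the completion of $D$ at $p$ is a matrix algebra by Tsen's theorem, and we say that $p$ is \emph{split}. The maximal $O_p$-orders are then the vertices of a Bruhat--Tits tree. Since $D$ is dense in its completion, $D^*$ acts transitively on the oriented edges of this tree.

Maximal orders $\cA_p$ correspond to regular, relatively minimal conic bundles over $O_p$ with function field $L$. The closed fibre is a valuation $w(\cA_p)$ of $L$. At a split point it is birational to $\PP^1\times\Gamma_p$, and an elementary transformation replaces $\cA_p$ by a neighbour in the tree.

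A \emph{system} is a family $\cA=(\cA_p)_p$ of maximal orders that are the stalks of a coherent sheaf on $\PP^1_k$. Two systems differ at finitely many points, and a system may be changed arbitrarily at finitely many points.

\begin{lemma}\label{lem:orders}
Let $\cA$ and $\cB$ be two systems.
\begin{enumerate}
\item\label{it:nolevel} There is $x\in D^*$ such that $x\cB_px^{-1}=\cA_p$ for every $p$ of degree greater than $\max\{1,\lfloor r/2\rfloor-1\}$.
\item\label{it:level} Let $p_0$ be a split point of degree $n\geq\max\{r,2\}$, and let $\cA^+_{p_0}$ and $\cB^+_{p_0}$ be neighbours of $\cA_{p_0}$ and $\cB_{p_0}$. There is $x\in D^*$ such that $x\cB^+_{p_0}x^{-1}=\cA^+_{p_0}$, and $x\cB_px^{-1}=\cA_p$ for every $p$ of degree at least $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $D$ is a matrix algebra. Lattices over $k[u]$ are free, so away from $u=\infty$ both systems are conjugate to the standard one. The group $\SL_2(k[u])$ preserves the standard system away from $\infty$. It permutes the neighbours at $p_0$ transitively, because it surjects onto $\SL_2$ of the residue field. This proves both assertions.

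Now let $D$ be a division algebra. In case~\ref{it:nolevel} put $n=0$ and $\cR=\cB$. In case~\ref{it:level}, let $\cR\subset\cB$ be the sheaf of orders obtained by replacing $\cB_{p_0}$ by $\cB_{p_0}\cap\cB^+_{p_0}$. The trace form identifies $\cB$ with a subsheaf of its dual, with quotient of length two at each ramified point. Hence the rank four bundle $\cB$ has degree $-r$, and $\cR$ has degree $-r-n$.

For every $p$ choose $y_p\in D^*$ with $y_p\cB_py_p^{-1}=\cA_p$, taking $y_p=1$ for almost all $p$. In case~\ref{it:level} we also require that $y_{p_0}$ conjugate $\cB^+_{p_0}$ to $\cA^+_{p_0}$. Choose a split point $p_1$ of degree one. The reduced norm takes every valuation at $p_1$. So we can change $y_{p_1}$, giving up the condition at $p_1$, in such a way that
\[
-\sum_p v_p(\Nrd y_p)\deg p=\mu,\qquad\text{where }\ \mu=\Big\lfloor\frac{r+n}{2}\Big\rfloor-1 .
\]
The bundle $\cI$ with stalks $y_p\cR_p$ has degree $2\mu-r-n$. By Riemann--Roch,
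\[
\chi(\cI)=2\mu-r-n+4>0,
\]
so $\cI$ has a non-zero section $x$. This section lies in $D^*$, since $D$ is a division algebra. The integers $n_p=v_p(\Nrd(y_p^{-1}x))$ are non-negative, and $\sum n_p\deg p=\mu$. Hence $n_p=0$ whenever $\deg p>\mu$. For such $p$ the element $y_p^{-1}x$ is a unit of $\cR_p$. So $x$ and $y_p$ conjugate $\cB_p$ to the same order, and at $p_0$ the same is true for $\cB^+_{p_0}$. This proves~\ref{it:nolevel}. It also proves~\ref{it:level}, where $\mu<n$ and $1<n$.
\end{proof}

\section{A bounded Sarkisov program}\label{sec:chain}

\subsection{Rulings of a conic field}

Let $F$ be a conic field. On a smooth projective surface $Z$ with function field $F$, let $\Delta=\Delta_Z$ be the reduced ramification curve of $\alpha$. It is compatible with push-forward under birational morphisms. If a ruling $k$ defines a morphism on $Z$ with fibre $\ell$, then $r(F,k)=\Delta\cdot\ell$. We call $Z$ a \emph{plane of $F$} if $Z\cong\PP^2$.

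The next statement is an instance of the logarithmic Sarkisov program \cite{BM,HM}. We prove it directly, since we need to know that no singular surface occurs.

\begin{proposition}\label{prop:rulings}
Let $r_0\geq3$, and let $k,k'$ be rulings of $F$ with $r(F,k)\leq r_0$ and $r(F,k')\leq r_0$. Then there are rulings $k=k_0,\dots,k_N=k'$ and planes $P_1,\dots,P_N$ of $F$ such that $k_{i-1}$ and $k_i$ are pencils of lines in $P_i$, and $\deg\Delta_{P_i}\leq2r_0$.
\end{proposition}

\begin{proof}
Choose a rational number $c$ with $cr_0<2<c(r_0+1)$, so that $0<c<1$. Put $\cK=K_Z+c\Delta$.

\emph{Step 1: the $\cK$-negative rays.} Every component $C$ of $\Delta$ satisfies
\[
(K_Z+\Delta)\cdot C=2p_a(C)-2+C\cdot(\Delta-C)\geq0 .
\]
This is clear if $p_a(C)\geq1$. If $C\cong\PP^1$, the residue of $\alpha$ is a connected double cover of $C$. It has at least two branch points, and each of them lies on another component of $\Delta$ \cite[\S3]{AM}.

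Since $\cK=(1-c)K_Z+c(K_Z+\Delta)$, it follows that every $\cK$-negative irreducible curve is $K_Z$-negative. An extremal ray that is negative on $\Delta$ is spanned by a component of $\Delta$. So by Mori's cone theorem, the $\cK$-negative extremal rays are $K_Z$-negative and are discrete in the half-space $\cK<0$. In particular, the $\cK$-minimal model program contracts only $(-1)$-curves.

Suppose that $\cK$ is not pseudo-effective. The program then ends either with a ruling that has $r\leq r_0$, or with a plane that has $\deg\Delta<3/c\leq2r_0$. Let $\Out(Z)$ be the non-empty set of all rulings and planes obtained in this way. Every ruling with $r\leq r_0$ that is a morphism on $Z$ belongs to $\Out(Z)$. Indeed its fibre is $\cK$-negative, so each reducible fibre contains a $\cK$-negative $(-1)$-curve.

\emph{Step 2: connectedness.} Call a plane adjacent to each of its pencils of lines. Call two rulings adjacent if they have $r\leq r_0$ and are the two projections of a surface $\PP^1\times\PP^1$. We show by induction on the Picard number $\rho$ that $\Out(Z)$ is connected for this relation.

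If $\rho\leq2$ and there are two negative rays, then $Z$ is $\mathbb F_1$ or $\PP^1\times\PP^1$, and the claim is clear. Let $\rho\geq3$. The negative rays are spanned by $(-1)$-curves $C$. The set $\Out(Z)$ is the union of the sets $\Out(Z_C)$, where $Z_C$ is obtained by contracting $C$.

Cut the closed cone of curves by an affine hyperplane to get a compact convex set. Below any negative level of $\cK$, this set has finitely many extreme points. As in the simplex algorithm, a negative extreme point that does not minimise $\cK$ is joined by an edge to an extreme point where $\cK$ is smaller. The minimising face is a polytope. Hence any two negative rays are connected by a chain of two-dimensional faces spanned by negative rays.

Let $C,C'$ span such a face. Then $C+C'$ is not big, so $C\cdot C'\leq1$. If $C\cdot C'=0$, both curves can be contracted in either order, so $\Out(Z_C)$ meets $\Out(Z_{C'})$. If $C\cdot C'=1$, then $C+C'$ is a $\cK$-negative fibre of a ruling, and this ruling lies in both sets. The claim follows by induction.

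\emph{Step 3.} Choose $Z$ on which $k$ and $k'$ are both morphisms. By Steps 1 and 2 they are connected in $\Out(Z)$. It remains to treat two adjacent rulings of a quadric $\PP^1\times\PP^1$. Project the quadric from a point outside $\Delta$. Both rulings become pencils of lines in a plane, and the ramification curve of this plane has degree at most $2r_0$.
\end{proof}

\subsection{Factorisation}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
In this proof, ``bounded'' means bounded in terms of $X$ alone. Fix a model $Y_0$ that is a Mori fibre space, and fix projective embeddings of $X$ and $Y_0$. It is enough to join $Y_0$ to $fY_0$. Take a sequence of links $Y_0,\dots,Y_N=fY_0$ and cut it at the links over a point. This leaves pieces $Y_a,\dots,Y_b$, with $a\leq b$, in which every link is over a curve or a surface.

We attach to each piece two bounded models $V$ and $V'$. If the base of $Y_a$ is a point, then $a=b$, and we take $V=V'=Y_a$. Otherwise, $V$ is the central model of the link preceding the piece, or $Y_0$ if there is none. Likewise $V'$ is the central model of the link following the piece, or $Y_N$ if there is none.

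\emph{Links over a point.} Let $\bar Y$ be the central model of such a link. The model attached to either end is $\bar Y$ itself, or it is a Fano threefold $Y$ that is a birational contraction of $\bar Y$. In the second case $H^0(\bar Y,-mK)\subset H^0(Y,-mK)$. So $Y\dashto\bar Y$ is a linear projection, and it has bounded degree.

It remains to join $V$ to $V'$ for a piece whose Mori fibre spaces have bases of positive dimension.

\emph{The two ends of a piece.} Suppose that $Y_a$ is a del Pezzo fibration. Then its base field is a pencil of bounded degree on $V$. Indeed, if $V$ is a central model, a general fibre $S$ is mapped to $V$ by a subsystem of $|-mK_S|$, so its image has degree at most $9m^2$.

Suppose that $Y_a$ is a conic bundle with base field $F$. A general fibre avoids the locus where $Y_a\dashto V$ is not an isomorphism, and it has degree $2m$ if $V$ is a central model. By Lemma~\ref{lem:spread}\ref{it:conic}, $F$ has a ruling $k$ of bounded degree on $V$ for which $r(F,k)$ is bounded.

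In both cases we have found a pencil of bounded degree on $V$ that is contained in the base field of $Y_a$. The same applies to $V'$ and $Y_b$.

\emph{The interior of a piece.} Let $F^0,\dots,F^M$ be the base fields of $Y_a,\dots,Y_b$, with consecutive repetitions removed. A link over a surface does not change the base field. So for $1\leq j\leq M$, the change from $F^{j-1}$ to $F^j$ occurs at a link over a curve, whose function field is a pencil $k^j\subset F^{j-1}\cap F^j$. Let $k^0\subset F^0$ and $k^{M+1}\subset F^M$ be the pencils found at the two ends.

The generic fibres over $k^j$ of the two ends of the $j$-th of these links are Mori surfaces. The map between them does not respect their fibrations. By Theorem~\ref{fact:isk}, whichever of them is a conic bundle has $K^2\geq1$, hence at most seven singular fibres.

For each $j$ there are now two possibilities. If $F^j$ has transcendence degree one, then $k^j=F^j=k^{j+1}$. Otherwise $F^j$ is a conic field, and $k^j,k^{j+1}$ are rulings of it with bounded $r$. In that case we insert between them the rulings given by Proposition~\ref{prop:rulings}. For each plane in that proposition, Lemma~\ref{lem:brauer}\ref{it:symbol} gives a bounded model of the form $W_{a',b'}$, and all pencils of lines of the plane have bounded degree on this model.

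We have obtained a sequence of pencils from $k^0$ to $k^{M+1}$ in which two consecutive distinct pencils have bounded degree on a common bounded model. Put $V$ before these models and $V'$ after them. Then any two consecutive models share a pencil of bounded degree.
\end{proof}

\begin{corollary}\label{cor:r0}
There is an integer $r_0$ such that the base field $F$ of every rational three-dimensional Mori conic bundle has a ruling $k$ with $r(F,k)\leq r_0$.
\end{corollary}

\begin{proof}
Join $\PP^3$ to the conic bundle by links, and consider the first Mori fibre space with base field $F$. It is reached by a link over a point, or by a link over a curve that changes the base field. Both cases were treated in the proof above.
\end{proof}

\section{Generators}\label{sec:gen}

For two models, write $V\sim_gV'$ if $\cD_g(V)=\sigma\cD_g(V')$ for some $\sigma\in\Inv(X)$. This is an equivalence relation, and $V\sim_g V'$ implies $V\sim_{g+1}V'$.

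\begin{proposition}\label{prop:pencil}
For every $d$ there is an integer $g$ with the following property. If a pencil $k$ has degree at most $d$ on two $d$-models $V$ and $V'$, then $V\sim_gV'$.
\end{proposition}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $d$. By Lemma~\ref{lem:spread}, we may replace $V$ and $V'$ by bounded models on which $k$ is a morphism, with generic fibres $S$ and $S'$ as in part~\ref{it:mmp} of that lemma. The vertical divisors of $V$ and $V'$ have bounded irregularity. The remaining divisors are the curves on $S$ and on $S'$.

Let $I\subset\Inv(X)$ be the group generated by the involutions in $\Aut(L/k)$. It preserves the set of vertical valuations. For Mori surfaces over $k$ with function field $L$, write $S_1\approx S_2$ if there is $\sigma\in I$ such that $S_1$ and $\sigma S_2$ have the same curves, apart from curves $E$ with $q(E)=0$. Here $q$ is computed over $\CC$. If $S\approx S'$, we are done. We join $S$ to $S'$ by links and distinguish three cases.

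\emph{Case 1: $L$ is rational over $k$.} Then $S$ and $S'$ are both isomorphic to $\PP^2_k$. The group $\Bir(\PP^2_k)$ is generated by involutions \cite[Theorem 1.1]{LS}. Hence $S'=\sigma S$ with $\sigma\in I$, and $S\approx S'$.

In the other two cases, all surfaces in the sequence have $K^2\leq4$.

\emph{Case 2: no conic bundle with $K^2\leq2$ occurs.} We check that $S_1\approx S_2$ for each link $S_1\dashto S_2$ in Theorem~\ref{fact:isk}. In case (a), the two surfaces differ by an involution. In case (b), the exceptional curve is $\PP^1_k$, which has $q=0$. In case (d), the two surfaces are equal.

In case (c), the surfaces are conic bundles with the same base field $F$ and with $r\in\{4,5\}$. By Lemma~\ref{lem:orders}\ref{it:nolevel}, there is $x\in\Aut(L/F)\subset I$ such that $S_1$ and $xS_2$ differ only in smooth fibres over points of degree one. These fibres are isomorphic to $\PP^1_k$, so again $S_1\approx S_2$. We conclude that $S\approx S'$.

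\emph{Case 3: a conic bundle with $K^2\leq2$ occurs.} By Theorem~\ref{fact:isk}, all surfaces in the sequence are then conic bundles with the same value of $K^2$. Each link either preserves the base field or changes it by an involution of $L$ over $k$. After translating $V'$ by an element of $I$, we may therefore assume that $S$ and $S'$ have the same base field $F$.

By Lemma~\ref{lem:spread}, we may replace $V$ and $V'$ by models $W_{a,b}$ and $W_{a',b'}$ of bounded degree, written in coordinates $(t,u)$ and $(t',u')$ of $F$. Since $\CC(t)=k=\CC(t')$, we may take $t'=t$. Then $u'$ is a M\"obius transform of $u$ with coefficients in $k$.

This transformation matches the ramification points of $\alpha$ in the two coordinates, and there are $8-K^2\geq6$ of them. Each is $\infty$ or a root of $ab$, respectively of $a'b'$, so it has bounded height over $\CC(t)$. A M\"obius transformation is determined by the images of three points. Hence ours has bounded height, which means that its coefficients can be taken to be polynomials in $t$ of bounded degree. So we may also take $u'=u$.

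Now $(a,b)=\alpha=(a',b')$. Lemma~\ref{lem:brauer}\ref{it:iso} gives a birational map $W_{a,b}\dashto W_{a',b'}$ over $F$ of bounded degree. It differs from the identity of $L$ by an element of $\Aut(L/F)\subset I$. Lemma~\ref{lem:spread}\ref{it:q} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Let $f\in\Bir(X)$, and join $X$ to $fX$ by the models of Theorem~\ref{thm:chain}. By Lemma~\ref{lem:spread}\ref{it:q} and Proposition~\ref{prop:pencil}, there is an integer $g$, depending only on $X$, such that consecutive models are related by $\sim_g$. Hence $\cD_g(X)=\sigma f\,\cD_g(X)$ for some $\sigma\in\Inv(X)$. This says that neither $\sigma f$ nor its inverse contracts a divisor of irregularity greater than $g$. So $\sigma f\in G_g(X)$.
\end{proof}

\section{Abelian quotients}\label{sec:ab}

From now on $X=\PP^3$. We use two results from the literature.

By \cite[Lemma 4.1]{BCDP}, there is an integer $c_0$ with the following property. For every link over a point, each divisor that it contracts or extracts is birational to $\PP^1\times\Gamma$ with $\gon(\Gamma)\leq c_0$. If an end of the link is a del Pezzo fibration, the same holds for each of its fibres.

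Call a link \emph{high} if it is of type II over a surface and its curve $\Gamma$ has gonality greater than $\gamma$. By \cite[Theorem D]{BLZ}, for $\gamma$ large there is a homomorphism $\Phi$ from the groupoid of birational maps between rational Mori fibre spaces to $\bigoplus_{M_\gamma}\ZZ/2\ZZ$. It sends each high link to the generator indexed by its marking, and all other links and isomorphisms to zero. We fix such a $\gamma$ with $\gamma\geq\max\{8,c_0,r_0\}$, where $r_0$ is given by Corollary~\ref{cor:r0}.

\subsection{Divisors of large gonality}

Call a divisor \emph{low} if it is birational to $\PP^1\times\Gamma$ with $\gon(\Gamma)\leq\gamma$. Let $\cE(Y)$ be the set of divisors of a model $Y$ that are not low. The stabiliser of $\cE(\PP^3)$ in $\Bir(\PP^3)$ is $G^\gamma(\PP^3)$.

Let $Y\to B$ be a Mori conic bundle with base field $F$, and let $k$ be a ruling of $F$. The surface $B$ is rational and has rational singularities. So every divisorial valuation of $F$ with non-rational residue curve is a curve on $B$, and is a closed point of $\PP^1_k$. Each divisor of $Y$ either dominates $B$, in which case it is a closed point of the generic conic, or is the preimage of a curve. The preimage of a rational curve is ruled over that curve or over a double cover of it, so it is low. In particular, the divisors of $Y$ that are vertical for $k$ are low.

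Let $\cA$ be a system that agrees with $Y$ at all points $p$ with $\Gamma_p$ non-rational. Then $\cE(Y)$ equals
\[
\cE(\cA):=\cE_F\cup\{w(\cA_p)\mid p\text{ split and }\gon(\Gamma_p)>\gamma\}.
\]
Here $\cE_F$ consists of those divisors that are not low and that dominate $B$ or lie over a ramified point. It depends only on $F$. We use this formula to define $\cE(\cA)$ for every system. A high link replaces one of the orders $\cA_p$ in the formula by a neighbour.

Call a Mori fibre space \emph{admissible} if it is a Fano threefold, a conic bundle, or an end of some link over a point.

\begin{lemma}\label{lem:consecutive}
Let $Y$ and $Y'$ be consecutive admissible members of a sequence of links. Then $\cE(Y)=\cE(Y')$, unless $Y\dashto Y'$ is a high link.
\end{lemma}

\begin{proof}
For a link over a point this follows from $\gamma\geq c_0$.

Consider a link over a surface. Its two ends have exactly one divisor over each non-rational curve of the base. These divisors are the same on both ends, except over the curve $\Gamma$ of a link of type II. So $\cE$ changes only if the link is high.

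In the remaining case, $Y$ and $Y'$ are joined by links over one and the same curve, because a non-admissible Mori fibre space has links only over its own base. The function field of this curve is a pencil $k$. The vertical divisors of $Y$ and $Y'$ are low, by the discussion above for a conic bundle and by the choice of $c_0$ for a del Pezzo fibration. A non-vertical divisor that is contracted or extracted by one of the links comes from blowing up a closed point of a del Pezzo surface over $k$. This point has degree at most $8$ \cite[Theorem 2.6]{Isk}, so the divisor is low as well.
\end{proof}

Let $\mathcal O$ be the orbit of $\cE(\PP^3)$ under $\Bir(\PP^3)$.

\begin{lemma}\label{lem:orbit}
The orbit $\mathcal O$ contains $\cE(Y)$ for every admissible $Y$. If $F$ is the base field of a Mori conic bundle and $k$ is a ruling with $r(F,k)\leq r_0$, then $\mathcal O$ contains $\cE(\cA)$ for every system $\cA$.
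\end{lemma}

\begin{proof}
Since $\gon(\Gamma_p)\leq\deg p$ and $\gamma\geq r_0$, Lemma~\ref{lem:orders}\ref{it:nolevel} shows that for fixed $F$ and $k$ all the sets $\cE(\cA)$ lie in one orbit of $\Aut(L/F)$. By Corollary~\ref{cor:r0}, a high link therefore does not change the orbit of $\cE$. Now join $\PP^3$ to $Y$ by links and apply Lemma~\ref{lem:consecutive}.
\end{proof}

\begin{lemma}\label{lem:vanish}
If $Y$ and $Y'$ are admissible and $\cE(Y)=\cE(Y')$, then $\Phi$ vanishes on $Y\dashto Y'$. In particular, $\Phi$ vanishes on $G^\gamma(\PP^3)$.
\end{lemma}

\begin{proof}
We show that the sequence of links in Theorem~\ref{fact:corti} contains no high link. Suppose that it does, and that the first one starts from $Y_i$. By Lemma~\ref{lem:consecutive} we have $\cE(Y_i)=\cE(Y)=\cE(Y')$. The centre of the link is a curve $\Gamma$ of gonality greater than $\gamma$ in the base locus of $Y_i\dashto Y'$.

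Resolve this map over the generic point of $\Gamma$ by blowing up curves. One of the exceptional divisors, say $E$, is ruled over a curve $\Gamma'$ that dominates $\Gamma$, and its general ruling is not contracted in $Y'$. As $\gon(\Gamma')\geq\gon(\Gamma)>\gamma$, the divisor $E$ is not low, and the rulings are its only covering family of rational curves.

A divisor that is exceptional over $Y'$ is covered by rational curves that are contracted in $Y'$. Indeed, the minimal model program over $Y'$, started from a resolution, contracts it at some step. So $E$ is a divisor of $Y'$. It is not a divisor of $Y_i$, which contradicts $\cE(Y_i)=\cE(Y')$.
\end{proof}

\subsection{The universal property}

Let $\lambda\colon\Bir(\PP^3)\to A$ be a homomorphism to an abelian group that vanishes on $G^\gamma(\PP^3)$. Then
\[
h\colon\mathcal O\to A,\qquad h\big(f\,\cE(\PP^3)\big)=\lambda(f),
\]
is well defined, and $h(f\cE)=\lambda(f)+h(\cE)$ for all $\cE\in\mathcal O$. Differences of values of $h$ are thus invariant under $\Bir(\PP^3)$. We abbreviate $h(\cE(\cA))$ to $h(\cA)$. The induction on the degree in the next proof is modelled on Milnor's computation of the $K$-groups of $k(u)$ \cite{Mil}.

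\begin{lemma}\label{lem:delta}
Let $F$ and $k$ be as in Lemma~\ref{lem:orbit}. For each split point $p$ there is an element $\delta_p\in A$ with $2\delta_p=0$ such that
\[
h(\cA^+)-h(\cA)=\delta_p
\]
whenever the system $\cA^+$ is obtained from $\cA$ by replacing $\cA_p$ by a neighbour.
\end{lemma}

\begin{proof}
We argue by induction on $n=\deg p$. If $n\leq\gamma$, then $\cE(\cA^+)=\cE(\cA)$ and we take $\delta_p=0$.

Let $n>\gamma$, and let $(\cA,\cA^+)$ and $(\cB,\cB^+)$ be two pairs as in the statement. We may conjugate the second pair by the element $x$ of Lemma~\ref{lem:orders}\ref{it:level}, since this does not change $h(\cB^+)-h(\cB)$. Then $\cA$ and $\cB$ differ only at finitely many split points $p'$ of degree less than $n$. The systems $\cA^+$ and $\cB^+$ differ at the same points, and have the same orders there as $\cA$ and $\cB$. Moving along the trees at these points and using the induction hypothesis, we get
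\[
h(\cB)-h(\cA)=\sum_{p'}\operatorname{dist}(\cA_{p'},\cB_{p'})\,\delta_{p'}=h(\cB^+)-h(\cA^+).
\]
So $h(\cA^+)-h(\cA)$ does not depend on the pair, and we call it $\delta_p$. Applying this to the reversed pair $(\cA^+,\cA)$ gives $\delta_p=-\delta_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ab}]
The kernel of $\Phi$ contains all commutators, and it contains $G^\gamma(\PP^3)$ by Lemma~\ref{lem:vanish}.

To prove surjectivity, let $Y\dashto Y'$ be a high link. By Lemma~\ref{lem:orbit} there are $f_1,f_2\in\Bir(\PP^3)$ with $\cE(Y)=\cE(f_1\PP^3)$ and $\cE(Y')=\cE(f_2\PP^3)$. The composition
\[
f_1\PP^3\dashto Y\dashto Y'\dashto f_2\PP^3
\]
is a Cremona transformation. By Lemma~\ref{lem:vanish}, its image under $\Phi$ is the generator indexed by the marking of the link.

Finally, let $\lambda$ and $h$ be as above. If two high links have the same marking, we can translate one of them by an element of $\Bir(\PP^3)$ so that both have the same base field and the same curve. By Corollary~\ref{cor:r0} and Lemma~\ref{lem:delta}, the difference $h(\cE(Y'))-h(\cE(Y))$ along a high link $Y\dashto Y'$ therefore depends only on the marking, and it is killed by $2$. This defines a homomorphism
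\[
\delta\colon\bigoplus_{M_\gamma}\ZZ/2\ZZ\to A .
\]
Given $f\in\Bir(\PP^3)$, join $\PP^3$ to $f\PP^3$ by links and add up the differences of $h$ between consecutive admissible members. By Lemma~\ref{lem:consecutive} only the high links contribute, so
\[
\lambda(f)=h(\cE(f\PP^3))-h(\cE(\PP^3))=\delta(\Phi(f)).
\]
Now take for $\lambda$ the quotient map by $[\Bir(\PP^3),\Bir(\PP^3)]\cdot G^\gamma(\PP^3)$. The formula shows that this subgroup contains the kernel of $\Phi$.
\end{proof}

\end{document}
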